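\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\newcommand{\tr}{\textnormal{tr}}
\newcommand{\ric}{\textnormal{Ric}}
\newcommand{\osc}{\textnormal{osc}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\ddbar}{\sqrt{-1}\partial\dbar}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\av}[1]{\mathbf{E}[#1]}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

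\title[Universal geometric estimates for the K\"ahler-Ricci flow]{Universal geometric estimates for the K\"ahler-Ricci flow and continuity of its limits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the time $t$ slice of every K\"ahler-Ricci flow on a compact manifold satisfies volume doubling, a local Sobolev inequality and an $L^p$ Poincar\'e inequality at all scales up to $\sqrt t$. The constants and exponents depend only on the dimension. No assumption is made on the curvature, the entropy, the K\"ahler class or the remaining existence time. We also prove that every $\bF$-limit of such flows, collapsed or not, is continuous in time in the Gromov-$W_1$ and Gromov-Hausdorff senses, and that each of its time slices is a Gromov-Hausdorff limit of the approximating slices.
\end{abstract}

\maketitle
{\footnotesize \tableofcontents}

\section{Introduction}

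Any sequence of pointed closed Ricci flows of a fixed dimension has a subsequence converging to a metric flow, by the compactness theorem of Bamler \cite{Bam20b}. The theorem has no hypotheses, and its conclusion is accordingly weak. The slices converge only at almost every time, and only in a sense which ignores regions of small conjugate heat measure. The theorem does not say that the limiting slices are locally compact, or that they vary continuously. Stronger conclusions have required a lower bound on the entropy \cite{Bam20c}, usually together with an upper bound on the scalar curvature \cite{ZhQ,BZ}, or else a bound on the Ricci curvature \cite{TZ}.

For the K\"ahler-Ricci flow, Hallgren, Jian, Song and Tian \cite{HJST} proved Gromov-Hausdorff and Gromov-$W_1$ continuity for the Type I blow-up limits of a projective flow based at Ricci vertices, where the scalar curvature is locally bounded by \cite{JST}. Jian and Song have since proved the Type I bound for the scalar curvature at every finite time singularity \cite{JS1}, and deduced diameter bounds and Gromov-Hausdorff convergence at the singular time \cite{JS2}; see also \cite{LZ,ZZ}. These results concern one fixed flow on a finite time interval, and their constants depend on the initial metric. The estimates of Guo, Phong, Song and Sturm \cite{GPSS1,GPSS2} need no curvature bound and allow collapsing. They are global, and depend on a background metric and on an integral bound for the volume density.

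The purpose of this paper is to show that the basic metric geometry of the K\"ahler-Ricci flow is controlled with no hypotheses at all. After time $t$, any K\"ahler metric has the doubling and Sobolev properties which a lower bound $\ric\geq -C(n)/t$ would give it, and the continuity theorem of \cite{HJST} holds for all limits of all compact K\"ahler-Ricci flows.

\subsection{Statement of the main results}

Let $X$ be a compact connected K\"ahler manifold of complex dimension $n\geq1$, and let $\omega(t)$, $t\in[0,T)$, be any smooth solution of
\begin{equation}\label{krf}
\partial_t\omega(t)=-\ric(\omega(t)).
\end{equation}
We write $B(x,t,r)$ for a geodesic ball at time $t$, and $|\cdot|$ for the volume at that time.

\begin{theorem}\label{main1}
There exist $C<\infty$ and $N>2$, depending only on $n$, such that the following hold for every solution of \eqref{krf}, every $t\in(0,T)$, $x\in X$ and $0<r\leq\sqrt t$. Write $B=B(x,t,r)$ and $2B=B(x,t,2r)$.
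\begin{enumerate}
\item $|2B|\leq C|B|$.
\item For every $u\in C_c^\infty(B)$,
$$\Big(\frac1{|B|}\int_B|u|^{\frac{2N}{N-2}}\,dg_t\Big)^{\frac{N-2}N}\leq\frac C{|B|}\int_B\big(r^2|\nabla u|^2+u^2\big)\,dg_t.$$
\item For every $u\in C^\infty(2B)$, with $p=2N$,
$$\osc_Bu\leq Cr\Big(\frac1{|2B|}\int_{2B}|\nabla u|^p\,dg_t\Big)^{1/p}.$$
\end{enumerate}
\end{theorem}

The estimates do not degenerate as $t$ approaches a singular time. They apply at unit scale to the normalized flow on any manifold with nef canonical bundle, without using abundance, and at every scale to any compact ancient solution. Gromov's compactness theorem and the stability of Poincar\'e inequalities \cite[Section 9]{Ch} give the following consequence.

\begin{corollary}\label{precompact}
The spaces $(X,t^{-1}g_t,x)$, taken over all solutions of \eqref{krf} of dimension $n$, all $t>0$ and all $x\in X$, with the volume normalized on the unit ball, form a precompact family in the pointed measured Gromov-Hausdorff topology. Every limit is locally doubling and supports a local $(1,p)$-Poincar\'e inequality, with constants depending only on $n$.
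\end{corollary}

The first step toward Theorem \ref{main1} is to recover the distance from the conjugate heat measures $\nu_{x,t;s}$. On every Ricci flow one has $d^s_{W_1}(\nu_{x,t;s},\nu_{y,t;s})\leq d_t(x,y)$. In the K\"ahler case there is a converse.

\begin{theorem}\label{main2}
For every $A<\infty$ there exists $\Lambda=\Lambda(n,A)<\infty$ such that, for every solution of \eqref{krf} and $3t/4\leq s<t<T$,
$$d^s_{W_1}(\nu_{x,t;s},\nu_{y,t;s})\leq A\sqrt{t-s}\quad\Longrightarrow\quad d_t(x,y)\leq\Lambda\sqrt{t-s}.$$
\end{theorem}

Thus the top slice of one of Bamler's $P^*$-parabolic neighborhoods is comparable to an ordinary ball.

Now let $(X_i,(g_{i,t})_{t\in[-T_i,0]})$ be any sequence of K\"ahler-Ricci flows on compact manifolds of dimension $n$, with $T_i\to T_\infty\in(0,\infty]$, and let $p_i\in X_i$ be arbitrary. By \cite{Bam20b}, along a subsequence,
\begin{equation}\label{Fconv}
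\big(X_i,(g_{i,t}),(\nu_{p_i,0;t})\big)\xrightarrow[i\to\infty]{\bF}\big(\cX,(\mu^\infty_t)\big)
\end{equation}
on compact time intervals. As usual, we represent the limit by a future continuous metric flow of full support.

\begin{theorem}\label{main3}
The following hold on the time interval $(-T_\infty,0)$.
\begin{enumerate}
\item $\cX$ is a continuous metric flow. The map $t\mapsto(\cX_t,d_t,\mu^\infty_t)$ is continuous in the Gromov-$W_1$ distance, and the slices in \eqref{Fconv} converge in this distance at every time, locally uniformly.
\item If $(z_i,t)$ is an $H_{2n}$-center of $(p_i,0)$, then a subsequence of $(X_i,d_{g_{i,t}},z_i)$ converges in the pointed Gromov-Hausdorff sense to $(\cX_t,d_t,z)$ for some $z\in\cX_t$.
\item If $t_j\to t$ and $z\in\cX_t$, then there are $z_j\in\cX_{t_j}$ such that $(\cX_{t_j},d_{t_j},z_j)\to(\cX_t,d_t,z)$ in the pointed Gromov-Hausdorff sense.
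\end{enumerate}
\end{theorem}

All three theorems start from one identity, Lemma \ref{identity}. It is a form of the classical evolution equation for $(T-t)\dot\varphi+\varphi+nt$ (see \cite{TZh,JST,JS2}), in which we use the metric $\omega(t)$ itself as the reference form. Integrated against the conjugate heat kernel, it bounds the average trace of a later metric with respect to the earlier ones. It also gives a weak Harnack inequality for $\omega(t)$-plurisubharmonic functions.

To pass from conjugate heat measures to volumes, we apply this Harnack inequality to the solution of an auxiliary Monge-Amp\`ere equation. The solution is forced to move half of the volume of $2B$ into $B$, and a Chern-Levine-Nirenberg inequality then bounds this mass by $|B|$. The use of auxiliary equations is in the spirit of \cite{GPSS1,GPSS2}, but here there is no background metric.

Theorem \ref{main3} requires a sharp form of Theorem \ref{main2}, in which lengths are distorted by a factor close to $1$. Along most of a geodesic, at a suitable scale, there is an almost parallel gradient $\nabla f$. We translate the conjugate heat measures in the directions $\nabla f$ and $J\nabla f$, and this reduces the sharp estimate to a differential inequality in the plane.

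\begin{remark}
The exponents $N$ and $p$ given by the proof are large. We do not obtain $N=2n$, or the Poincar\'e inequality with $p=2$, and we prove no partial regularity for collapsed limits.
\end{remark}

The paper has four further sections. Section \ref{prelim} contains conventions and estimates valid on any Ricci flow. In Section \ref{distance} we derive the basic identity and prove Theorem \ref{main2}. Theorem \ref{main1} is proved in Section \ref{slices} and Theorem \ref{main3} in Section \ref{continuity}.

\section{Conventions and preliminary results}\label{prelim}

\subsection{Notation and conventions}

We use the Riemannian metric $g_t=2\omega(t)(\cdot,J\cdot)$. Then $\partial_tg=-2\ric$, and
$$\Delta u=\tr_\omega\ddbar u,\qquad|\nabla u|^2=\tr_\omega(\sqrt{-1}\partial u\wedge\dbar u),\qquad R=\tr_\omega\ric(\omega).$$
For a tangent vector $V$,
\begin{equation}\label{conv}
\begin{gathered}
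2\ddbar u(V,JV)=\nabla^2u(V,V)+\nabla^2u(JV,JV),\\
\ric(\omega)(V,JV)=\ric(V,V).
\end{gathered}
\end{equation}
A smooth function $w$ is $\omega$-psh if $\omega_w:=\omega+\ddbar w\geq0$.

The heat operator is $\Box=\partial_t-\Delta$. Since $\Box R=2|\ric|^2$, a flow starting at time $0$ satisfies $R\geq-n/t$. For $s<t$, let $d\nu_{x,t;s}=K(x,t;\cdot,s)\,dg_s$ be the conjugate heat measure, and let $P_{t,s}u(x)=\int u\,d\nu_{x,t;s}$. A conjugate heat flow is a family of probability measures with $\mu_s=\int\nu_{x,t;s}\,d\mu_t(x)$. It satisfies $\frac d{dt}\int u\,d\mu_t=\int\Box u\,d\mu_t$. The $W_1$-distance of $g_s$ is denoted by $d^s_{W_1}$.

Unless stated otherwise, $c$ and $C$ are positive constants depending only on $n$.

\subsection{Heat kernel estimates}

The estimates in this subsection do not use the K\"ahler condition. The following facts are standard; see \cite[Sections 2, 3 and Proposition 5.13]{Bam20a}.

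\begin{lemma}\label{basic}
Let $\tau=t-s>0$ and $H=H_{2n}=(2n-1)\pi^2/2+4$.
\begin{enumerate}
\item $|\nabla P_{t,s}u|\leq P_{t,s}|\nabla u|$ and $|\nabla P_{t,s}u|^2\leq\sup u^2/(2\tau)$. The $W_1$-distance between two conjugate heat flows is nondecreasing in time.
\item $\iint d_s^2\,d\nu_{x,t;s}\,d\nu_{y,t;s}\leq d_t^2(x,y)+H\tau$. In particular, $(x,t)$ has an $H$-center at time $s$, that is, a point $z$ with $\int d_s^2(z,\cdot)\,d\nu_{x,t;s}\leq H\tau$.
\item $\int\big(|\nabla\log K(x,t;\cdot,s)|^2+R\big)\,d\nu_{x,t;s}\leq n/\tau$.
\end{enumerate}
\end{lemma}

The first part of the next lemma is Wang's Harnack inequality \cite{Wa} on a Ricci flow.

\begin{lemma}\label{wang}
Let $\tau=t-s>0$. For bounded $u\geq0$,
\begin{equation}\label{wangeq}
(P_{t,s}u(x))^2\leq e^{d_t^2(x,y)/(2\tau)}P_{t,s}(u^2)(y).
\end{equation}
If $\mu,\mu'$ are conjugate heat flows with $d^t_{W_1}(\mu_t,\mu'_t)\leq A\sqrt\tau$, and $\mu_s(E)\geq1/2$, then $\mu'_s(E)\geq c(A)>0$.
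\end{lemma}

\begin{proof}
We may assume that $u$ is smooth. Let $\gamma:[s,t]\to X$ be a minimizing $g_t$-geodesic from $y$ to $x$, of speed $v=d_t(x,y)/\tau$. Put $u_\sigma=P_{\sigma,s}u$ and $F(\sigma)=P_{t,\sigma}(u_\sigma^2)(\gamma(\sigma))$. By Lemma \ref{basic}(1),
$$F'\leq P_{t,\sigma}\big(-2|\nabla u_\sigma|^2+2vu_\sigma|\nabla u_\sigma|\big)(\gamma(\sigma))\leq\tfrac12v^2F.$$
This gives \eqref{wangeq}.

For the second statement, note that $P_{t,s}1_E\geq1/4$ on a set of $\mu_t$-measure at least $1/4$. Under an optimal coupling of $\mu_t$ and $\mu'_t$, the pairs $(x,y)$ with $P_{t,s}1_E(x)\geq1/4$ and $d_t(x,y)\leq8A\sqrt\tau$ therefore have measure at least $1/8$. For these pairs, \eqref{wangeq} gives $P_{t,s}1_E(y)\geq e^{-32A^2}/16$.
\end{proof}

\begin{lemma}\label{L4}
If the flow is defined on $[0,t]$ with $t\geq4$, then
$$\int_{t-2}^{t-1}\int|\nabla\log K(x,t;\cdot,\sigma)|^4\,d\nu_{x,t;\sigma}\,d\sigma\leq C.$$
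\end{lemma}

\begin{proof}
Write $d\nu=(4\pi\tau)^{-n}e^{-F}dg$, and let $\cN(\tau)$ and $\cW(\tau)$ be the pointed Nash entropy and Perelman entropy. By \cite[Proposition 5.2]{Bam20a},
\begin{gather*}
\tau\cN'=\cW-\cN=\tau\int(|\nabla F|^2+R)\,d\nu-n,\\
\cW'=-2\tau\int\Big|\ric+\nabla^2F-\frac g{2\tau}\Big|^2d\nu.
\end{gather*}
The first quantity lies in $[-2n,0]$ for $\tau\leq2$. Hence $\cW(1)-\cW(2)\leq C$. The equation $\Box R=2|\ric|^2$ and Lemma \ref{basic}(3) give $\int_1^2\int|\ric|^2d\nu\,d\tau\leq C$. Therefore $\int_1^2\int|\nabla^2F|^2d\nu\,d\tau\leq C$. Finally,
$$\int|\nabla F|^4d\nu=\int\dv(|\nabla F|^2\nabla F)\,d\nu\leq C\int|\nabla^2F||\nabla F|^2d\nu,$$
and the Cauchy-Schwarz inequality completes the proof.
\end{proof}

The last estimate is a variant of \cite[Lemma 3.1]{BZ}. Unlike the corresponding estimate in \cite[Section 2]{HJST}, it does not involve the entropy.

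\begin{lemma}\label{worldline}
If the flow is defined on $[0,t]$ and $t/2\leq s<t$, then
$$d^s_{W_1}(\nu_{y,t;s},\delta_y)\leq C\sqrt{t-s}\,\Big(1+\int_s^tR_+(y,\sigma)\,d\sigma\Big).$$
\end{lemma}

\begin{proof}
Let $\Box u=0$ on $[s,t]$ with $|\nabla u|\leq1$. Fix $0<\rho\leq\sqrt{t-s}$ and put
$$Q=\pm\Delta u-\rho^{-1}(1-|\nabla u|^2)-\rho(R+n\rho^{-2}).$$
Then $Q\leq\pm\Delta u$. Since $\Box\Delta u=2\langle\ric,\nabla^2u\rangle$, we have $\Box Q\leq-\rho^{-1}|\nabla^2u|^2$, which is at most $-Q^2/(2n\rho)$ where $Q\geq0$. The maximum principle gives $Q\leq2n/\rho$ at time $s+\rho^2$. Hence $|\partial_tu|\leq C/\rho+\rho R_+$ at that time. We integrate this along $\{y\}\times[s,t]$ and take the supremum over $u$.
\end{proof}

\subsection{Monge-Amp\`ere equations}

We use two classical facts on a compact K\"ahler manifold $(X,\omega)$.

The first is \cite[Theorem 4]{Yau}. Let $F(x,w)$ be smooth and nondecreasing in $w$, and suppose that $\int e^{F(x,w_0)}\omega^n=\int\omega^n$ for some constant $w_0$. Then $\omega_w^n=e^{F(x,w)}\omega^n$ has a smooth solution with $\omega_w>0$.

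The second is the comparison principle \cite{GZ}. For every $\omega$-psh function $w$ and every constant $a$,
\begin{equation}\label{comparison}
\int_{\{w<a\}}\omega^n\leq\int_{\{w<a\}}\omega_w^n.
\end{equation}

\section{Distance estimates for the K\"ahler-Ricci flow}\label{distance}

\subsection{The basic identity}

Fix $t\in(0,T)$. For $\sigma\in[t/2,t]$, define
\begin{equation}\label{psi}
\psi(x,\sigma)=-\int_\sigma^t\big((t-\sigma')R(x,\sigma')+n\big)\,d\sigma',\qquad\Theta=\tr_{\omega(\sigma)}\omega(t).
\end{equation}
Since $R(\cdot,\sigma')\geq-n/\sigma'$, the integrand is at least $(t-\sigma')R_+$. In particular, $\psi\leq0$.

\begin{lemma}\label{identity}
We have
\begin{equation}\label{formid}
\omega(t)=\omega(\sigma)-(t-\sigma)\ric(\omega(\sigma))+\ddbar\psi,\qquad\Box\psi=2n-\Theta.
\end{equation}
Consequently, let $w\in C^\infty(X)$, $y\in X$ and $t/2\leq s<t$, and write $\nu_\sigma=\nu_{y,t;\sigma}$. Then
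\begin{equation}\label{intid}
\begin{split}
w(y)-\int w\,d\nu_s&+\int|\psi|\,d\nu_s\\
&+\int_s^t\!\!\int\tr_{\omega(\sigma)}\big(\omega(t)+\ddbar w\big)\,d\nu_\sigma\,d\sigma=2n(t-s).
\end{split}
\end{equation}
\end{lemma}

\begin{proof}
Since $\partial_\sigma\ric(\omega)=\ddbar R$, the right side of the first equation in \eqref{formid} is independent of $\sigma$. It equals $\omega(t)$ at $\sigma=t$. Taking the trace gives $\Delta\psi=\Theta-n+(t-\sigma)R$, and the second equation follows. Thus
$$\Box(\psi+w)=2n-\tr_{\omega(\sigma)}(\omega(t)+\ddbar w).$$
Integrating against $\nu_\sigma$ and using $\psi(\cdot,t)=0$, we obtain \eqref{intid}.
\end{proof}

\subsection{Concentration with respect to the final metric}

In the next proposition, the measure lives at time $s$, but the distance is that of time $t$.

\begin{proposition}\label{concentration}
There exists $C_0=C_0(n)$ such that, for $y\in X$ and $t/2\leq s<t$,
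$$\int d_t(y,\cdot)\,d\nu_{y,t;s}\leq C_0\sqrt{t-s}.$$
\end{proposition}

\begin{proof}
Let $D=d_t(y,\cdot)$ and $\nu_\sigma=\nu_{y,t;\sigma}$. Almost everywhere we have $\sqrt{-1}\partial D\wedge\dbar D\leq\omega(t)$, and hence $|\nabla D|^2_{g_\sigma}\leq\Theta$. By Lemma \ref{basic}(3) and the lower bound for $R$,
$$\Big|\frac d{d\sigma}\int D\,d\nu_\sigma\Big|=\Big|\int\langle\nabla D,\nabla\log K\rangle\,d\nu_\sigma\Big|\leq\Big(\int\Theta\,d\nu_\sigma\Big)^{\frac12}\Big(\frac{2n}{t-\sigma}\Big)^{\frac12}.$$
Taking $w=0$ in \eqref{intid} gives $\int_{t-\tau}^t\int\Theta\,d\nu_\sigma d\sigma\leq2n\tau$ for $\tau\leq t/2$. The integral of the right side above over $[t-\tau,t-\tau/2]$ is therefore at most $2n\sqrt\tau$. We sum over $\tau=2^{-k}(t-s)$, $k\geq0$, and use that $\int D\,d\nu_\sigma\to0$ as $\sigma\to t$.
\end{proof}

We fix $\theta=\theta(n)\in(0,1)$ with $4C_0\sqrt\theta\leq1$. Then, for $r^2\leq t/2$,
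\begin{equation}\label{half}
\nu_{x,t;t-\theta r^2}\big(B(x,t,r/2)\big)\geq1/2.
\end{equation}

\begin{proof}[\bf Proof of Theorem \ref{main2}]
Let $\tau=t-s$ and $E=B(x,t,2C_0\sqrt{2\tau})$. Proposition \ref{concentration} gives $\nu_{x,t;t-2\tau}(E)\geq1/2$. Applying Lemma \ref{wang} on $[s-\tau,s]$, we get $\nu_{y,t;t-2\tau}(E)\geq c(A)$. Proposition \ref{concentration}, applied at $y$, now shows that $d_t(y,E)\leq C_0\sqrt{2\tau}/c(A)$.
\end{proof}

\begin{remark}
If $T<\infty$, taking $s=3T/4$ in Theorem \ref{main2} shows that the diameter stays bounded as $t\to T$. This recovers the global diameter bound of \cite{JS2}, with no use of base point freeness or of the Type I estimate.
\end{remark}

\section{Geometry of the time slices}\label{slices}

In this section the time $t$ is fixed and omitted from the notation. Volumes and integrals are taken with respect to $\omega^n$, which is a dimensional multiple of $dg_t$.

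\subsection{A mean value inequality and volume doubling}

\begin{lemma}\label{harnack}
There exists $C_1=C_1(n)$ with the following property. Let $r^2\leq t/2$ and $m=\nu_{x,t;t-\theta r^2}$. If $w\leq0$ is $\omega$-psh and $d(x,y)\leq2r$, then
$$m\big(\{w<C_1(w(y)-r^2)\}\big)\leq1/8.$$
\end{lemma}

\begin{proof}
By \eqref{wangeq} and \eqref{intid},
$$\Big(\int\sqrt{-w}\,dm\Big)^2\leq e^{2/\theta}\int(-w)\,d\nu_{y,t;t-\theta r^2}\leq e^{2/\theta}\big(2nr^2-w(y)\big).$$
The lemma follows from Chebyshev's inequality.
\end{proof}

Next we prove a weighted Chern-Levine-Nirenberg inequality which uses only one derivative of the cutoff function. It holds on any compact K\"ahler manifold.

\begin{lemma}\label{CLN}
Let $v,w$ be $\omega$-psh with $0\leq v\leq M$, and let $L>0$. Let $0\leq\chi\leq1$ be Lipschitz with $|\nabla\chi|\leq1/\rho$. Then
$$\int\chi^{2n}e^{w/L}\omega_v^n\leq C\Big(1+\frac ML+\frac M{\rho^2}\Big)^n\int_{\{\chi>0\}}e^{w/L}\omega^n.$$
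\end{lemma}

\begin{proof}
Fix $1\leq k\leq n$ and put $S=\omega_v^{k-1}\wedge\omega^{n-k}$. Write
$$\cL a=\ddbar a\wedge S,\qquad[a,b]=\textnormal{Re}(\sqrt{-1}\partial a\wedge\dbar b)\wedge S.$$
Since $S$ is closed and positive, $[\cdot,\cdot]$ is positive semidefinite and $\int a\,\cL b=-\int[a,b]$.

Let $G=e^{w/L}$, $F=e^{v/M}-4$ and $\eta=\chi^k$. Then $-3\leq F\leq-1$, and
$$\cL F\geq\frac{(\omega_v-3\omega)\wedge S}M+\frac{[F,F]}3,\qquad-F\cL G\geq\frac{[G,G]}G-\frac{3G\,\omega\wedge S}L.$$
On the other hand,
\begin{align*}
\int\eta^2(G\cL F-F\cL G)&=-2\int\eta\big(G[\eta,F]-F[\eta,G]\big)\\
&\leq\int\Big(\frac{\eta^2G[F,F]}3+\frac{\eta^2[G,G]}G+12G[\eta,\eta]\Big).
\end{align*}
We have $[\eta,\eta]\leq k^2\rho^{-2}\chi^{2k-2}\omega\wedge S$, and $[\eta,\eta]=0$ almost everywhere on $\{\chi=0\}$. Hence the integrals $I_k=\int_{\{\chi>0\}}\chi^{2k}G\,\omega_v^k\wedge\omega^{n-k}$ satisfy
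$$I_k\leq\big(3+3M/L+12n^2M/\rho^2\big)I_{k-1}.$$
The lemma follows by induction on $k$.
\end{proof}

\begin{proposition}\label{meanvalue}
Let $r^2\leq t/2$ and $L\geq r^2$. Suppose that $w\leq0$ is $\omega$-psh, and that $w(y)\geq-L$ at some point with $d(x,y)\leq2r$. Then
$$\int_{B(x,r)}e^{w/L}\omega^n\geq c\,|B(x,2r)|.$$
\end{proposition}

\begin{proof}
Let $m$ be as in Lemma \ref{harnack}, and set
$$E=\overline B(x,r/2)\cap\{w\geq-2C_1L\},\qquad O=B(x,3r/4)\cap\{w>-3C_1L\}.$$
By \eqref{half} and Lemma \ref{harnack}, $m(E)\geq3/8$. Put $M=(2C_1+2)r^2$, and choose a smooth function $0\leq h\leq M$ with $h=0$ on $E$ and $h=M$ outside $O$. For $\beta>0$ we solve
$$\omega_v^n=e^{\beta(v-h)}\omega^n,\qquad\omega_v>0.$$
This is Berman's approximation of the plurisubharmonic envelope of $h$ \cite{Ber}. The maximum principle gives $0\leq v\leq M$, and bounds $\beta(v-h)$ from above independently of $\beta$. We fix $\beta\geq r^{-2}$ so large that $v\leq h+r^2$. The value of $\beta$ will not enter the constants.

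We claim that $v<M-r^2$ on $B(x,2r)$. Otherwise Lemma \ref{harnack}, applied to $v-M$, would show that $\{v-M<-2C_1r^2\}$ has $m$-measure at most $1/8$. This is impossible, because that set contains $E$.

It follows that $\omega_v^n\leq\omega^n$ outside $O$, and that $\omega_v^n\leq e^{-1}\omega^n$ on $B(x,2r)\setminus O$. The two measures have the same total mass, so
$$\int_O\omega_v^n=|O|+\int_{X\setminus O}(\omega^n-\omega_v^n)\geq\tfrac12|B(x,2r)|.$$
We now apply Lemma \ref{CLN} with $\rho=r/4$, and with $\chi=1$ on $B(x,3r/4)$ and $\chi=0$ outside $B(x,r)$. Since $e^{w/L}\geq e^{-3C_1}$ on $O$, the proposition follows.
\end{proof}

Taking $w=0$ gives the doubling inequality for $r^2\leq t/2$. In a geodesic space, doubling at all radii up to $r_0$ implies doubling up to any fixed multiple of $r_0$, by a covering argument. Hence there exists $N=N(n)>2$ such that
\begin{equation}\label{doubling}
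|B(x,r)|\leq C(r/\rho)^N|B(x,\rho)|\qquad\text{for }0<\rho\leq r\leq10\sqrt t.
\end{equation}

\subsection{A capacity estimate}

\begin{lemma}\label{capacity}
Let $B=B(x,r)$ with $r\leq2\sqrt t$, and let $0\leq u\leq1$ be Lipschitz with compact support in $B$. Put $\Omega=\{u>0\}$ and $E=\{u=1\}$. If $|E|\geq\alpha|\Omega|>0$, then
$$r^2\int|\nabla u|^2+|E|\geq c(n,\alpha)\,|E|^{1-\frac2N}|B|^{\frac2N}.$$
\end{lemma}

\begin{proof}
Put $\rho=Ar(|\Omega|/|B|)^{1/N}$. By \eqref{doubling}, we can choose $A=A(n)$ so that, whenever $\rho\leq r$,
\begin{equation}\label{bigballs}
|B(y,\rho)|>4|\Omega|\qquad\text{for all }y\in B(x,2r).
\end{equation}
Let $k_0=k_0(n,\alpha)\geq3$ be an integer to be chosen. If $\rho>r/k_0$, then $|E|\geq c(n,\alpha)|B|$ and the lemma holds. We therefore assume that $\rho\leq r/k_0$.

Choose a smooth function $0\leq G\leq2$, supported in $\Omega$, with $G=2$ on $\{u\geq1/2\}$. Since $\int G\leq2|\Omega|<|X|$, we can solve
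$$\omega_w^n=\big(G+e^{w/\rho^2}\big)\omega^n,\qquad\omega_w>0.$$
The maximum principle gives $w\leq0$. By \eqref{comparison}, the volume $a$ of $\{w<-\rho^2\}$ satisfies $a\leq2|\Omega|+e^{-1}a$. Thus
\begin{equation}\label{sublevel}
|\{w<-\rho^2\}|\leq4|\Omega|.
\end{equation}

We next show that the sublevel sets of $w$ decay, by a covering argument of Krylov-Safonov type. Fix $\Gamma=\Gamma(n)>1$ with $e^{-\Gamma}\leq c/2$, where $c$ is the constant in Proposition \ref{meanvalue}. For $0\leq k\leq k_0$, put
$$L_k=\Gamma^k\rho^2,\qquad S_k=\{w<-L_k\}\cap B(x,2r-k\rho).$$
For $y\in S_{k+1}$, let $\rho_y>0$ be the distance from $y$ to $\{w\geq-L_k\}$. By \eqref{bigballs} and \eqref{sublevel}, $\rho_y<\rho$. Hence $B_y=B(y,\rho_y)$ is contained in $S_k$. Proposition \ref{meanvalue} gives $\int_{B_y}e^{w/L_k}\geq c|B_y|$, and so
$$|B_y\setminus S_{k+1}|\geq|B_y\cap\{w\geq-L_{k+1}\}|\geq\tfrac c2|B_y|.$$
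Vitali's covering lemma and \eqref{doubling} now give $|S_{k+1}|\leq C|S_k\setminus S_{k+1}|$. Therefore $|S_{k+1}|\leq(1-c')|S_k|$ for some $c'=c'(n)>0$. We choose $k_0$ so that $4(1-c')^{k_0}\leq\alpha/2$. Then $w\geq-L_{k_0}$ on a subset of $E$ of volume at least $|E|/2$.

On $\{u\geq1/2\}$, the arithmetic-geometric mean inequality gives $\Delta w\geq n(2^{1/n}-1)\geq1/2$. With $\varphi=(u-1/2)_+$, we obtain
\begin{align*}
\frac{|E|}{16(\rho^2+L_{k_0})}&\leq\int\frac{\varphi^2\Delta w}{\rho^2-w}\\
&=-\int\Big(\frac{2\varphi\langle\nabla\varphi,\nabla w\rangle}{\rho^2-w}+\frac{\varphi^2|\nabla w|^2}{(\rho^2-w)^2}\Big)\leq\int|\nabla u|^2.
\end{align*}
The lemma follows from the definition of $\rho$.
\end{proof}

\subsection{Proof of Theorem \ref{main1}}

\begin{proof}[\bf Proof of Theorem \ref{main1}]
Item (1) is contained in \eqref{doubling}.

We prove item (2) for all $r\leq2\sqrt t$, by truncation. Normalize the distance and the measure so that $r=1$ and $|B|=1$, and put $q=2N/(N-2)$. Let $u\geq0$ be Lipschitz with compact support in $B$. For $k\in\mathbb Z$, set
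$$a_k=|\{u\geq2^k\}|,\qquad u_k=\min\{(2^{1-k}u-1)_+,1\}.$$
If $a_k>4^{-q}a_{k-1}$, then Lemma \ref{capacity} applies to $u_k$. Thus, for every $k$,
$$a_k^{2/q}\leq C\Big(\int|\nabla u_k|^2+a_k\Big)+\frac1{16}a_{k-1}^{2/q}.$$
We multiply by $4^k$, sum over $k$, and absorb the last term. This gives
$$\|u\|_q^2\leq C\sum_k4^ka_k^{2/q}\leq C\int(|\nabla u|^2+u^2).$$

For item (3), normalize so that $r=1$ and $|2B|=1$. Let $\varphi\geq0$ be Lipschitz with compact support in $2B$, and put $a(l)=|\{\varphi>l\}|$. If $a(0)\leq c$, then the term of order zero in the Sobolev inequality for $(\varphi-l)_+$ can be absorbed by H\"older's inequality. Hence, for $l'>l\geq0$,
$$(l'-l)\,a(l')^{1/q}\leq C\|\nabla\varphi\|_p\,a(l)^{\frac12-\frac1p}.$$
Since $\frac12-\frac1p-\frac1q=\frac1p>0$, De Giorgi's iteration gives
\begin{equation}\label{supbound}
\sup\varphi\leq C\|\nabla\varphi\|_p\,a(0)^{1/p}.
\end{equation}

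Now suppose that $\osc_Bu=1$. Since $B$ is connected, $u(B)$ is an interval of length $1$. Divide its interior into $j$ open intervals of equal length. One of them, say $I$, satisfies $|u^{-1}(I)|\leq1/j$. Let $0\leq\chi\leq1$ have compact support in $2B$, with $\chi=1$ on $B$ and $|\nabla\chi|\leq2$. The function $\varphi=2j\chi\,\textnormal{dist}(u,\mathbb R\setminus I)$ has supremum $1$. For large $j$, \eqref{supbound} gives
$$1\leq Cj^{-1/p}\big(j\|\nabla u\|_p+1\big).$$
Choosing $j=j(n)$ large, we obtain $\|\nabla u\|_p\geq c$. This proves item (3).
\end{proof}

\section{Continuity of limits of the K\"ahler-Ricci flow}\label{continuity}

Except in subsection \ref{sharp}, we consider a K\"ahler-Ricci flow on $[0,1]$ and a point $x_0\in X$, and we write $\mu_t=\nu_{x_0,1;t}$.

\subsection{A lower bound for the conjugate heat measure}

We first show that no ball at bounded distance can be invisible to $\mu_s$.

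\begin{proposition}\label{mass}
For any $\eta,A,r>0$ there exists $c=c(n,\eta,A,r)>0$ such that the following holds. If $s\in[\eta,1-\eta]$ and $d^s_{W_1}(\delta_x,\mu_s)\leq A$, then $\mu_s(B(x,s,r))\geq c$.
\end{proposition}

\begin{proof}
In this proof, constants may depend on $n,\eta,A,r$. We may assume that $r^2\leq\eta/4$. Put $\sigma=s-\theta r^2$. By \eqref{half} and Lemma \ref{wang}, $\mu_\sigma(B(x,s,r/2))\geq c$.

Define $\psi$ by \eqref{psi} with final time $t=s+\eta/2$, and note that $\sigma\geq t/2$. Integrating \eqref{intid}, with $w=0$, against $\mu_t$ gives $\int|\psi|\,d\mu_\sigma\leq2n$. Hence there is $y\in B(x,s,r/2)$ with $|\psi(y,\sigma)|\leq C$. For this point,
$$\int_s^{s+\eta/4}R_+(y,\sigma')\,d\sigma'\leq C.$$
By Lemma \ref{worldline}, there is a constant $\tau\in(0,\eta/4]$ with $d^s_{W_1}(\nu_{y,s+\tau;s},\delta_y)\leq r/4$. In particular,
$$\nu_{y,s+\tau;s}(B(x,s,r))\geq1/2.$$

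Let $z$ be an $H$-center of $(x_0,1)$ at time $s+\tau$. Then
$$d^s_{W_1}(\nu_{y,s+\tau;s},\nu_{z,s+\tau;s})\leq r+A+\sqrt H.$$
Theorem \ref{main2} gives $d_{s+\tau}(y,z)\leq C$, so $d^{s+\tau}_{W_1}(\delta_y,\mu_{s+\tau})\leq C$. A second application of Lemma \ref{wang} completes the proof.
\end{proof}

\begin{corollary}\label{dense}
For any $\eta,A,r>0$ there exists $\delta=\delta(n,\eta,A,r)\in(0,\eta)$ such that, for $s$ and $x$ as in Proposition \ref{mass} and $s<t\leq s+\delta$, there is $y\in X$ with $d^s_{W_1}(\nu_{y,t;s},\delta_x)\leq r$.
\end{corollary}

\begin{proof}
Since $\mu_s=\int\nu_{y,t;s}\,d\mu_t(y)$, some $y$ satisfies $\nu_{y,t;s}(B(x,s,r/2))\geq c$. By Lemma \ref{basic}(2), this ball contains a point $z$ with $d^s_{W_1}(\delta_z,\nu_{y,t;s})\leq\sqrt{H\delta}/c$. It suffices to take $\delta$ small.
\end{proof}

\subsection{Sharp distance distortion in an almost split direction}\label{sharp}

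In this subsection the flow is defined on $[-8,0]$. Let $s\in[-1,0)$, and let $\gamma:[0,\ell]\to X$ be a smooth curve of unit speed for $g_s$. Suppose that we are given points $y_a\in X$ with
\begin{equation}\label{hyp1}
d^s_{W_1}(\nu_{y_a,0;s},\delta_{\gamma(a)})\leq\varepsilon'\leq1\qquad\text{for all }a\in[0,\ell].
\end{equation}
If $|a-a'|\leq1$, then $d^{-1}_{W_1}(\nu_{y_a,0;-1},\nu_{y_{a'},0;-1})\leq3$. Theorem \ref{main2} and the triangle inequality therefore give
\begin{equation}\label{coarse}
d_0(y_a,y_{a'})\leq C(1+|a-a'|)\qquad\text{for all }a,a'.
\end{equation}
The following proposition improves the constant to almost $1$.

\begin{proposition}\label{onescale}
For any $\varepsilon\in(0,1)$ there exist $\ell\geq1$ and $\varepsilon'\in(0,1)$, depending only on $n$ and $\varepsilon$, such that the following holds. Assume \eqref{hyp1}, and let $f$ be a smooth solution of $\Box f=0$ on $X\times[-4,s]$ with
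\begin{equation}\label{hyp2}
|\nabla f|\leq1,\qquad f(\gamma(\ell),s)-f(\gamma(0),s)\geq\ell-\varepsilon'.
\end{equation}
Then $d_0(y_0,y_\ell)\leq(1+\varepsilon)\ell$.
\end{proposition}

\begin{proof}
We use three large parameters $\lambda$, $\ell$ and $A$, with $\ell\geq10\lambda$. They are chosen in this order at the end of the proof, depending only on $n$ and $\varepsilon$. Suppose that there is a sequence of counterexamples with this $\ell$ and with $\varepsilon'\to0$. We omit the index of the sequence, and write $o(1)$ for quantities tending to zero along it.

Let $V=\nabla f$ and $U=J\nabla f$. For $|b|\leq2\lambda$, put
$$\beta(\sigma)=b\,1_{[-2,-1]}(\sigma),\qquad\Box_b=\Box-\beta U.$$
Given a function $u$ on $X$ and a time $\sigma\in[-4,s]$, let $\hat u$ solve $\Box_b\hat u=0$ with $\hat u(\cdot,\sigma)=u$. We define probability measures $m_\sigma=m_\sigma^{a,b}$ by
$$\int u\,dm_\sigma^{a,b}=\hat u(\gamma(a),s).$$
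For time-dependent $u$ we have $\frac d{d\sigma}\int u\,dm_\sigma=\int\Box_bu\,dm_\sigma$. Moreover, $m^{a,0}_\sigma=\nu_{\gamma(a),s;\sigma}$, and $m_\sigma^{a,b}$ is a conjugate heat flow for $\sigma\leq-2$. Since $\Box\hat u^2=2\beta\hat u\,U\hat u-2|\nabla\hat u|^2\leq\beta^2\hat u^2/2$, we have
\begin{equation}\label{girsanov}
\Big(\int u\,dm^{a,b}_\sigma\Big)^2\leq e^{b^2/2}\int u^2\,dm^{a,0}_\sigma.
\end{equation}
Finally, put $\kappa(a)=1-\langle\nabla f,\gamma'(a)\rangle_{g_s}\in[0,2]$. By \eqref{hyp2}, $\int_0^\ell\kappa\,da\leq\varepsilon'$.

The first claim says that $a$ and $b$ translate $m^{a,b}$ along $V$ and $U$.

\begin{claim}\label{translate}
With $C=C(n,\lambda)$, we have
\begin{equation}\label{hessian}
\int_{-4}^s\int|\nabla^2f|^2\,dm_\sigma\,d\sigma\leq C\kappa^{1/2}.
\end{equation}
Moreover, if $\sigma\in[-4,-2]$ and $u$ is $\Lambda$-Lipschitz for $g_\sigma$, then
\begin{equation}\label{derivs}
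\Big|\partial_a\!\int u\,dm_\sigma-\int Vu\,dm_\sigma\Big|+\Big|\partial_b\!\int u\,dm_\sigma-\int Uu\,dm_\sigma\Big|\leq C\Lambda\kappa^{1/4}.
\end{equation}
\end{claim}

\begin{proof}
At $(\gamma(a),s)$, both $1-|\nabla f|^2$ and $|V-\gamma'|^2$ are at most $2\kappa$. Also,
$$\Box_b(1-|\nabla f|^2)\geq2|\nabla^2f|^2-2|\beta||\nabla^2f|.$$
Integrating against $m$ gives
$$\iint|\nabla^2f|^2\,dm\,d\sigma\leq\kappa+|b|\iint|\nabla^2f|\,dm\,d\sigma.$$
By the case $b=0$ and \eqref{girsanov}, the last integral is at most $C\kappa^{1/2}$. This proves \eqref{hessian}.

For \eqref{derivs} we may assume that $u$ is smooth. The Bochner formula gives
$$\Box_b|\nabla\hat u|^2\leq-2|\nabla^2\hat u|^2+2|\beta||\nabla^2f||\nabla\hat u|^2.$$
Let $G=e^{|\nabla f|^2/16}$ and $\Phi=G|\nabla\hat u|^2$. Then
\begin{align*}
G^{-1}\Box_b\Phi&\leq-2|\nabla^2\hat u|^2+\tfrac12|\nabla^2\hat u||\nabla\hat u||\nabla^2f|\\
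&\qquad+|\nabla\hat u|^2\big(3|\beta||\nabla^2f|-\tfrac18|\nabla^2f|^2\big)\\
&\leq-|\nabla^2\hat u|^2+36\beta^2|\nabla\hat u|^2.
\end{align*}
The maximum principle gives $|\nabla\hat u|\leq C\Lambda$. Integrating against $m$ then gives $\int_\sigma^s\int|\nabla^2\hat u|^2\,dm\,d\sigma'\leq C\Lambda^2$.

For $Z=V$ or $Z=U$, since $J$ is parallel and independent of time, we have
\begin{equation}\label{commute}
\Box_b(Z\hat u)=-2\langle\nabla Z,\nabla^2\hat u\rangle+\beta\langle\nabla_ZU-\nabla_UZ,\nabla\hat u\rangle,
\end{equation}
and $|\nabla Z|=|\nabla^2f|$. By \eqref{hessian}, the function $\sigma'\mapsto\int Z\hat u\,dm_{\sigma'}$ therefore has oscillation at most $C\Lambda\kappa^{1/4}$ on $[\sigma,s]$. On the other hand,
$$\partial_a\!\int u\,dm_\sigma=\langle\nabla\hat u,\gamma'\rangle(\gamma(a),s),\qquad\partial_b\!\int u\,dm_\sigma=\int_{-2}^{-1}\!\!\int U\hat u\,dm_{\sigma'}\,d\sigma'.$$
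The second formula holds because $\Box_b\partial_b\hat u=1_{[-2,-1]}U\hat u$. Since $|V-\gamma'|^2\leq2\kappa$, this proves \eqref{derivs}.
\end{proof}

Let $I=[-4,-3]$ and $\Sigma=(0,\ell)\times(-2\lambda,2\lambda)$. For a function $u$ on $X\times I$, define a function on $\Sigma$ by
$$\av u(a,b)=\int_I\int u\,dm^{a,b}_\sigma\,d\sigma.$$
Let $\bm$ be the measure $dm^{a,b}_\sigma\,d\sigma\,da\,db$, and let $\|\cdot\|_p$ denote the norm of $L^p(\bm)$. Write $dm^{a,b}_\sigma=\varrho\,dg_\sigma$. For $\sigma\in I$, the density $\varrho$ is an average of conjugate heat kernels based at time $-2$. By Lemma \ref{L4}, the convexity of $|\nabla\varrho|^4/\varrho^3$, and \eqref{hessian},
\begin{equation}\label{norms}
\|\nabla\log\varrho\|_4\leq C(n,\lambda,\ell),\qquad\|\nabla^2f\|_2=o(1).
\end{equation}

We need to extend \eqref{derivs} beyond Lipschitz functions. Call a sequence of smooth functions $u$ on $X\times I$ \emph{tame} if it satisfies two conditions. First, $\|u\|_2$ is bounded. Second, for every $\delta>0$ there are functions $u'$, with spatial Lipschitz constants bounded along the sequence, such that $\limsup\bm(\{|u-u'|>\delta\})\leq\delta$.

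\begin{claim}\label{tame}
If $u$ is tame, then $\av{Vu}-\partial_a\av u$ and $\av{Uu}-\partial_b\av u$ tend to zero in the sense of distributions on $\Sigma$.
\end{claim}

\begin{proof}
Let $\cE(u)$ be the pairing of either expression with a fixed test function. By \eqref{derivs}, $\cE(u')\to0$ when $u'$ is uniformly Lipschitz. Integration by parts gives
$$\int Zv\,dm_\sigma=-\int v\,(\dv Z+Z\log\varrho)\,dm_\sigma.$$
So \eqref{norms} yields $|\cE(v)|\leq C\|v\|_{4/3}+o(1)\|v\|_2$ for every Lipschitz $v$.

Let $T_k$ denote truncation at height $k$. Since $\|u\|_2$ is bounded, $\|u-T_ku\|_{4/3}\leq Ck^{-1/2}$. For fixed $k$, we can make $\limsup\|T_ku-T_ku'\|_{4/3}$ arbitrarily small. We conclude by taking $v=u-T_ku'$.
\end{proof}

Define $\psi$ and $\Theta$ on $X\times[-4,0]$ by \eqref{psi}, with final time $0$, and put $q=e^{\psi/A}\in(0,1]$. Choose $D\in C^\infty(X)$ with
$$0\leq D\leq2\ell,\qquad|\nabla D|_{g_0}\leq1,\qquad\big|D-\min\{d_0(y_0,\cdot),2\ell\}\big|\leq1.$$
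By \eqref{formid}, $\Box q=q(2n-\Theta)/A-|\nabla q|^2/q$. Integrating over $I$ against $m$, we get
\begin{equation}\label{energy}
\av{q\Theta/A+|\nabla q|^2/q}\leq\frac{2n}A+\int(1-q)\,dm_{-3}.
\end{equation}

\begin{claim}\label{aretame}
The functions $q$, $qD$, $Vq$ and $Uq$ are tame.
\end{claim}

\begin{proof}
Here constants may depend on $n,\lambda,\ell,A$. Recall that $|\nabla D|^2\leq\Theta$. By \eqref{energy}, the functions $|\Box q|$, $|\nabla q|^2/q$ and $q|\nabla D|^2$ are bounded in $L^1(\bm)$. In particular, all four functions are bounded in $L^2(\bm)$. We also have
$$\Box(qD)=D\,\Box q-\langle\nabla q,\nabla D\rangle-\dv(q\nabla D).$$
Thus $u=q$ and $u=qD$ are bounded functions with $\Box u=\alpha-\dv Y$, where $\|\alpha\|_1+\|Y\|_2\leq C$.

Divide $I$ into intervals $[\sigma_j,\sigma_j+h]$. On each of them, let $u'$ solve the heat equation with $u'=u$ at time $\sigma_j$, and put $e=u-u'$. Then $e$ is bounded, and
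\begin{align*}
\frac d{d\sigma}\int e^2dm_\sigma&=2\int\big(e\alpha+\langle\nabla e+e\nabla\log\varrho,Y\rangle-|\nabla e|^2\big)dm_\sigma\\
&\leq C\int\big(|\alpha|+|Y|^2+|\nabla\log\varrho|^2\big)dm_\sigma.
\end{align*}
Hence $\|e\|_2^2\leq Ch$. By Lemma \ref{basic}(1), for any fixed $h'\in(0,h)$ the function $u'$ is uniformly Lipschitz on $[\sigma_j+h',\sigma_j+h]$. Taking $h$, and then $h'/h$, small shows that $q$ and $qD$ are tame.

Now take $u=q$. We use the truncation argument of \cite{BM}. Let $\phi(0)=\phi'(0)=0$ and $\phi''=1_{(-\delta,\delta)}$. Integrating $\Box\phi(e)=\phi'(e)\Box q-\phi''(e)|\nabla e|^2$ gives
$$\int_{\{|e|<\delta\}}|\nabla e|^2\,d\bm\leq C\delta.$$
Taking $\delta=h^{1/4}$, we see that $\nabla q-\nabla u'$ tends to zero in measure as $h\to0$, uniformly along the sequence.

It remains to approximate $Zu'$, for $Z=V,U$ and fixed $h$. On $[\sigma_j+h',\sigma_j+h]$, the Bochner formula bounds $\nabla^2u'$ in $L^2(\bm)$. By \eqref{commute} with $\beta=0$ and \eqref{norms}, $\Box(Zu')\to0$ in $L^1(\bm)$ on this interval. So $Zu'$ differs by $o(1)$ in $L^1(\bm)$ from the solution of the heat equation which agrees with it at time $\sigma_j+h'$. That solution is uniformly bounded, hence uniformly Lipschitz from time $\sigma_j+2h'$ on. Taking $h'/h$ small completes the proof.
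\end{proof}

We now use the identity \eqref{formid} in the direction $V$. By \eqref{conv}, at a time $\sigma\in I$,
$$(VD)^2\leq|V|^2_{g_0}=|V|^2+2\sigma\ric(V,V)+\cH\psi,$$
where $\cH u=\nabla^2u(V,V)+\nabla^2u(U,U)$. Since $2VD\leq1+(VD)^2$ and $q\cH\psi\leq A\cH q$, we obtain
\begin{equation}\label{pointwise}
V(qD)\leq1+\tfrac A2\cH q+\sigma q\ric(V,V)+D\,Vq.
\end{equation}
We examine the last three terms in turn.

First, $\cH q=V(Vq)+U(Uq)+O(|\nabla^2f||\nabla q|)$. By \eqref{norms} and Claims \ref{tame} and \ref{aretame}, the difference $\av{\cH q}-(\partial_a^2+\partial_b^2)\av q$ tends to zero in the sense of distributions.

Second,
$$\ric(V,V)=\dv\big(\nabla_VV-(\Delta f)V\big)+(\Delta f)^2-|\nabla^2f|^2.$$
Integrating by parts and using \eqref{norms} and \eqref{energy}, we find that $\av{\sigma q\ric(V,V)}\to0$ in $L^1(\Sigma)$.

Third, by \eqref{hyp1} and Lemma \ref{basic}(1), for $\sigma\in I$ the measures $m_\sigma^{a,0}$ and $\nu_{y_a,0;\sigma}$ differ by $o(1)$ in total variation, uniformly in $a$ and $\sigma$. Since $1-q\leq|\psi|/A$, \eqref{intid} gives
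\begin{equation}\label{axis}
\int(1-q)\,dm^{a,0}_\sigma\leq\frac{8n}A+o(1).
\end{equation}
By \eqref{girsanov}, $\int(1-q)\,dm_\sigma^{a,b}\leq C(n,\lambda)A^{-1/2}+o(1)$. With \eqref{energy}, this yields
\begin{equation}\label{errors}
|\av{D\,Vq}|+|\av{(1-q)D}|\leq C'A^{-1/4}+o(1),
\end{equation}
where $C'$ denotes a constant depending on $n,\lambda,\ell$ but not on $A$.

If $u$ is uniformly bounded, then $\av u$ is uniformly Lipschitz on $\Sigma$. This follows by applying \eqref{derivs} at time $-2$ to $P_{-2,\sigma}u$. Along a subsequence, $\av{qD}\to\cD$ and $A\av{q-1}\to\Psi$ uniformly. From \eqref{pointwise} and \eqref{axis} we conclude that
\begin{equation}\label{plane}
\partial_a\cD\leq1+C'A^{-1/4}+\tfrac12(\partial_a^2+\partial_b^2)\Psi,\qquad\Psi\leq0,\qquad\Psi(a,0)\geq-8n,
\end{equation}
where the first inequality holds in the sense of distributions.

We test \eqref{plane} with $k(a,b)=\phi(a)\zeta(b)$, where $\zeta(b)=(1-|b|/\lambda)_+^2$. The function $\phi$ is symmetric about $\ell/2$. It vanishes on $[0,1]$, equals $\sin^2((a-1)/\lambda)$ on $[1,1+\pi\lambda/2]$, and equals $1$ on $[1+\pi\lambda/2,\ell/2]$. Then
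$$\phi''\geq-2\lambda^{-2}\phi,\qquad\zeta''=2\lambda^{-2}1_{(-\lambda,\lambda)}-4\lambda^{-1}\delta_0,\qquad\int\zeta\,db=\frac{2\lambda}3.$$
Hence $(\partial_a^2+\partial_b^2)k\geq-4\lambda^{-1}\phi(a)\delta_0(b)$ as measures. Since $\cD$ and $\Psi$ are continuous, mollification shows that $k$ is an admissible test function. We obtain
\begin{equation}\label{tested}
-\frac3{2\lambda}\int_\Sigma\phi'\zeta\,\cD\,da\,db\leq\ell+\frac{24n\ell}{\lambda^2}+C'A^{-1/4}.
\end{equation}
The left side is an average of $\cD$ over points with $a\geq\ell-3\lambda$, minus an average over points with $a\leq3\lambda$.

By Proposition \ref{concentration}, $\int|D-D(y_a)|^2\,d\nu_{y_a,0;\sigma}\leq C\ell$ for $\sigma\in I$. So \eqref{girsanov} gives
$$|\av D(a,b)-D(y_a)|\leq C(n,\lambda)\sqrt\ell+o(1).$$
Combining this with \eqref{coarse}, \eqref{errors} and \eqref{tested}, we arrive at
$$D(y_\ell)-D(y_0)\leq\ell+\frac{24n\ell}{\lambda^2}+C(n,\lambda)\sqrt\ell+C'A^{-1/4}+o(1).$$
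For a counterexample, the left side is at least $(1+\varepsilon)\ell-2$. This is a contradiction if we choose first $\lambda$, then $\ell$, and then $A$ sufficiently large.
\end{proof}

\subsection{Uniform continuity in time}

We return to a flow on $[0,1]$.

\begin{proposition}\label{almostisom}
For any $\eta,A,\varepsilon>0$ there exists $\delta=\delta(n,\eta,A,\varepsilon)>0$ such that the following holds. Let $t\in[\eta,1-\eta]$, and let $y,y'$ belong to
$$G_t=\{x\in X:d^t_{W_1}(\delta_x,\mu_t)\leq A\}.$$
Then, for $t-\delta\leq s<t$,
$$d_t(y,y')-\varepsilon\leq d^s_{W_1}(\nu_{y,t;s},\nu_{y',t;s})\leq d_t(y,y').$$
\end{proposition}

\begin{proof}
Let $W(r)$ be the $W_1$-distance between the conjugate heat measures of $(y,t)$ and $(y',t)$ at time $t-4r^2$. It is nonincreasing in $r$, and at most $d_t(y,y')\leq2A$.

Let $\varepsilon_1\in(0,1)$, and let $\ell,\varepsilon'$ be the corresponding constants in Proposition \ref{onescale}. Take a large integer $k$ and scales $1>r_1>\dots>r_{k+1}$ with $8r_1^2\leq\eta$. We choose each $r_{j+1}$ so small, in terms of $r_j$, that $2\sqrt H\,r_{j+1}\leq\varepsilon'r_j$, and that $4r_{j+1}^2$ is at most the constant $\delta(n,\eta/2,3A+3,\varepsilon'r_j)$ of Corollary \ref{dense}.

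For some $j$ we have $W(r_{j+1})-W(r_j)\leq2A/k$. Put $r=r_j$ and $s'=t-4r_{j+1}^2$. Let $z,z'$ be $H$-centers of $(y,t),(y',t)$ at time $s'$, and join them by a minimizing $g_{s'}$-geodesic $\gamma$. Its length $L$ satisfies $L\leq W(r_{j+1})+2r$.

By duality, there is a smooth solution $f$ of the heat equation on $[t-4r^2,t]$ with $|\nabla f|\leq1$ and $f(y',t)-f(y,t)\geq W(r)-r$. Then
\begin{equation}\label{deficit}
f(z',s')-f(z,s')\geq W(r)-3r\geq L-2A/k-5r.
\end{equation}
Every point $x$ of $\gamma$ satisfies $d^{s'}_{W_1}(\delta_x,\mu_{s'})\leq3A+3$. By Corollary \ref{dense}, there are points $y_a$ with $d^{s'}_{W_1}(\nu_{y_a,t;s'},\delta_{\gamma(a)})\leq\varepsilon'r$. At the two endpoints we take $y$ and $y'$.

Divide $\gamma$ into arcs of length $\ell r$ and one shorter arc. Call an arc of length $\ell r$ good if $f$ increases along it by at least $(\ell-\varepsilon')r$. By \eqref{deficit}, the other arcs of length $\ell r$ have total length at most $(\ell/\varepsilon')(2A/k+5r)$. After parabolic rescaling by $r$, we apply Proposition \ref{onescale} to the good arcs, and \eqref{coarse} to all the others. This gives
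$$d_t(y,y')\leq(1+\varepsilon_1)\big(W(r_{k+1})+2r_1\big)+\frac{C\ell}{\varepsilon'}\Big(\frac Ak+r_1\Big).$$
We choose first $\varepsilon_1$ small, and then $k$ large and $r_1$ small. The proposition follows with $\delta=4r_{k+1}^2$.
\end{proof}

\begin{proposition}\label{equicont}
For any $\eta,\varepsilon>0$ there exists $\delta=\delta(n,\eta,\varepsilon)>0$ such that, for $s,t\in[\eta,1-\eta]$ with $|t-s|\leq\delta$,
$$d_{GW_1}\big((X,d_s,\mu_s),(X,d_t,\mu_t)\big)\leq\varepsilon.$$
\end{proposition}

\begin{proof}
Let $s<t$ and $A\geq2\sqrt H$, and apply Proposition \ref{almostisom} with $\varepsilon/2$. As in \cite[Lemma 4.18]{Bam20b}, for $x$ in the time $s$ slice and $y$ in the time $t$ slice, we put
$$d(x,y)=\inf_{w\in G_t}\big(d^s_{W_1}(\delta_x,\nu_{w,t;s})+d_t(w,y)\big)+\varepsilon/2.$$
The two inequalities in Proposition \ref{almostisom} show that this extends $d_s$ and $d_t$ to a metric on the disjoint union of the slices.

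We estimate the cost of the coupling $d\nu_{y,t;s}(x)\,d\mu_t(y)$. Let $z$ be an $H$-center of $(x_0,1)$ at time $t$. We take $w=y$ if $y\in G_t$, and $w=z$ otherwise. Outside $G_t$ we have $d_t(z,\cdot)\geq A/2$. By Lemma \ref{basic}(2), the cost is at most
$$\frac\varepsilon2+\sqrt{H\delta}+2\int_{X\setminus G_t}d_t(z,\cdot)\,d\mu_t\leq\frac\varepsilon2+\sqrt{H\delta}+\frac{4H}A.$$
It remains to choose $A$ large and then $\delta$ small.
\end{proof}

\subsection{Proof of Theorem \ref{main3}}

\begin{proof}[\bf Proof of Theorem \ref{main3}]
By Proposition \ref{equicont} and parabolic rescaling, the maps
$$t\mapsto(X_i,d_{g_{i,t}},\nu_{p_i,0;t})$$
are equicontinuous in the Gromov-$W_1$ distance on compact subintervals of $(-T_\infty,0)$. Every subsequence has a further subsequence which converges to $(\cX_t,d_t,\mu^\infty_t)$ for almost every $t$ \cite[Lemma 6.7]{Bam20b}. Since $\cX$ is future continuous, its slices are right continuous in the Gromov-$W_1$ distance.

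Approximating an arbitrary time from the right, we see that the slices converge at every time. By equicontinuity, the convergence is locally uniform and the limit is continuous. Gromov-$W_1$ continuity of $(\cX_t,d_t,\mu^\infty_t)$ is equivalent to continuity of the metric flow \cite[Theorem 4.31]{Bam20b}. This proves item (1).

For item (2), we use the standard fact that a lower mass bound upgrades convergence of measures to Gromov-Hausdorff convergence \cite{ALW}. Embed the time $t$ slices isometrically in one complete separable metric space, so that $\nu_{p_i,0;t}\to\mu^\infty_t$ in $W_1$. Every point of $\cX_t$ is a limit of points of $X_i$, since $\mu^\infty_t$ has full support.

Conversely, suppose that $x_i\in X_i$ stays at bounded distance from $z_i$. By Proposition \ref{mass}, the balls of any fixed radius about $x_i$ have measure bounded below. By tightness, a subsequence of $x_i$ converges, and its limit lies in the support of $\mu^\infty_t$. This applies to $z_i$ itself, and proves item (2).

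The lower bound of Proposition \ref{mass} passes to the slices of $\cX$, locally uniformly in time. The same argument, applied to the Gromov-$W_1$ convergence $\cX_{t_j}\to\cX_t$, proves item (3).
\end{proof}

\end{document}
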